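\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title{Conformal invariance of double-dimer loops on closed Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

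\begin{document}
\maketitle

\begin{abstract}
Two independent dimer covers of a graph on a surface form a family of disjoint loops. In this paper, we prove that on a closed Riemann surface of any genus $g\ge1$, with any finite set of marked points, the isotopy class of the macroscopic loops converges in total variation to a universal, conformally invariant law. The result holds for Temperleyan graphs with possibly non-reversible weights, and the only analytic hypothesis is that the random walk converges to Brownian motion. Moreover, we obtain the limit probabilities from the expansion in trace functions of a Fredholm determinant depending on a flat rank two connection. Finally, in the absence of marked points, we express this determinant through a zeta-regularised Laplacian and harmonic differentials.
\end{abstract}

\section{Introduction}

The dimer model is one of the few models of two-dimensional statistical mechanics in which conformal invariance can be reached by exact computation. Superimposing two independent dimer covers produces a family of disjoint loops, and Kenyon predicted that these \emph{double-dimer loops} have a conformally invariant scaling limit. The model makes sense on any surface, and the basic question about the loops is topological: one marks finitely many points and asks for the law of the isotopy class of the loops in their complement.

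In planar domains this question has been answered. Kenyon \cite{Ken} showed that a Kasteleyn determinant twisted by a flat $SL_2(\CC)$ connection is a generating function for the isotopy class, and that its limit is conformally invariant. Dub\'edat \cite{Dub19} identified the limit with an isomonodromic tau function, and Basok and Chelkak \cite{BC} deduced the convergence of the individual probabilities. With the estimate of \cite{BW}, these are the probabilities for nested $\mathrm{CLE}_4$. More recently, convergence as curves was obtained in the half-plane \cite{OAI}, and for isoradial graphs in simply and multiply connected planar domains \cite{Li}.

In positive genus, the known results concern the height function and the associated spanning forests. The torus was treated in \cite{BdT,Dub15,DG}. Berestycki, Laslier and Ray \cite{BLR1,BLR2} introduced the Temperleyan model on a general Riemann surface, and proved that its height fluctuations converge when the random walk satisfies an invariance principle and a uniform crossing estimate. Basok \cite{Bas} identified the limit with a compactified free field for a class of regular graphs. These results do not give the isotopy class of the loops. For instance, a loop separating the two handles of a genus two surface does not contribute to the monodromy of the height. To our knowledge, convergence of the isotopy class was open in every genus $g\ge2$, and on the torus with two or more marked points.

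Two features make closed surfaces harder. First, the twisted determinant counts configurations with signs that are not determined by the isotopy class, so it is no longer the generating function of a probability law. Second, the graph has a dimer cover only after $2g-2$ vertices are removed, and the determinant depends on the microscopic behaviour of harmonic functions at these defects.

In this paper, we prove convergence in every genus $g\ge1$ and with any number of marked points, without a crossing estimate or any regularity of the graph. We resolve the signs by enlarging the structure group to $GL_2(\CC)$, which records an additional homology class. We then cut the surface into discs and write the twisted determinant as a Fredholm determinant on the cuts. The defects and the marked points are controlled by two local estimates that use only planarity and the invariance principle. The law of the loops is recovered by expanding the limit in the monodromy variables.

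\textbf{Outline of the paper.} Section \ref{sec:setup} describes the model and the results. In Section \ref{sec:K} we expand the twisted determinant over loops and relate it to a linear system for harmonic functions. Section \ref{sec:local} contains the local estimates, which are used in Section \ref{sec:det} to take the limit of the determinant. The limit law is derived in Section \ref{sec:law}, and Section \ref{sec:zeta} gives a closed formula for unitary connections. The appendices contain a lemma on Fredholm determinants and a check on the torus.

\section{Setup and overview of the results}\label{sec:setup}

Let $\Sigma$ be a closed Riemann surface of genus $g\ge1$, with distances measured in a smooth conformal metric. Fix disjoint sets $\bp=\{p_1,\dots,p_{2g-2}\}$ of \emph{monomers} and $\bz=\{z_1,\dots,z_n\}$ of \emph{marked points}, where $n\ge0$. If $g=1$ we take $n\ge1$, which loses nothing because marked points can be forgotten.

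Let $\Gamma_\delta$ be the graph of a regular cell decomposition of $\Sigma$ whose cells have diameter at most $\delta$. It carries weights $c(v,e)\ge0$, for each vertex $v$ and edge $e\ni v$, with $\sum_ec(v,e)=1$. These are the transition probabilities of a random walk $X_t$, which we trace continuously along the edges. A function is \emph{harmonic} if it is harmonic for this walk.

The Temperleyan superposition has a black vertex for each vertex and each face of $\Gamma_\delta$, and a white vertex for each edge. An edge $e$ is joined to its endpoints $v$ with weight $c(v,e)$, and to its two faces with weight $1$. All faces of the superposition are quadrilaterals. Following \cite{BLR1}, we remove white vertices $e_1,\dots,e_{2g-2}$ converging to $p_1,\dots,p_{2g-2}$, and call the resulting graph $G_\delta$. After moving the embedding slightly, we may assume that every point of $\bp\cup\bz$ lies in an open quadrilateral, and that $e_i$ is a corner of the one containing $p_i$. Our hypotheses, as $\delta\to0$, are the following.
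\begin{itemize}
\item[(H1)] $G_\delta$ has a dimer cover of positive weight.
\item[(H2)] For every coordinate disc, and vertices $x_\delta$ converging to a point $x$ in it, the walk from $x_\delta$ converges in law to Brownian motion from $x$. Both are stopped on leaving the disc, and curves are compared uniformly up to reparametrisation.
\end{itemize}
The first hypothesis only says that the model is defined. See \cite{Bas} for a construction of approximating graphs on any $(\Sigma,\bp)$.

\subsubsection*{The limit law of the loops}

Let $m_1,m_2$ be independent dimer covers of $G_\delta$, each sampled with probability proportional to its weight. From the loops of $m_1\cup m_2$, delete those that bound a disc containing at most one marked point. The isotopy class $\lambda$ of the remaining loops in $\Sigma\setminus\bz$ is the (macroscopic) \emph{lamination}. We write $|\lambda|$ for its number of loops. We write $\ell(\lambda)$ for its geodesic length in a fixed hyperbolic metric in which the marked points are opened into geodesic boundaries. Given a reference cover $m_0$, we also define the \emph{flux}
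\begin{equation}
\sigma:=[m_1-m_0]+[m_2-m_0]\in H_1:=H_1(\Sigma;\ZZ),
\end{equation}
where dimers are oriented from white to black.

Our main result, Theorem \ref{thm:law}, is that \emph{under (H1) and (H2) the law of $\lambda$ converges in total variation, with all exponential moments of $\ell(\lambda)$, to a law that depends only on the conformal type of $(\Sigma,\bp,\bz)$.}

\subsubsection*{The generating function}

Let $\cR$ be the set of pairs $(\chi,\rho)$, where $\chi:H_1\to\CC^*$ is a character and $\rho:\pi_1(\Sigma\setminus\bz)\to SL_2(\CC)$ is a representation with unipotent monodromy around each marked point. Put $\tr_\lambda\rho:=\prod_{\gamma\in\lambda}\tr\rho(\gamma)$. In Theorem \ref{thm:det} we show that the twisted Kasteleyn determinants converge to a Fredholm determinant $\cZ(\chi,\rho)$ built from Brownian motion. The limit law is then given by
\begin{equation}\label{eq:main}
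\cZ(\chi,\rho)=\sum_{\sigma,\lambda}c_{\sigma,\lambda}\,\chi(\sigma)\tr_\lambda\rho,\qquad
\PP(\lambda)=\frac{2^{|\lambda|}\sum_\sigma|c_{\sigma,\lambda}|}{\sum_{\sigma,\lambda'}2^{|\lambda'|}|c_{\sigma,\lambda'}|}.
\end{equation}
For $n=0$ and unitary $\chi,\rho$, Theorem \ref{thm:zeta} expresses $\cZ$ as a zeta-regularised determinant times a determinant of harmonic differentials evaluated at the monomers.

\section{Twisted Kasteleyn matrices and associated linear systems}\label{sec:K}

Fix a character $\varepsilon:\pi_1(\Sigma\setminus\bp)\to\{\pm1\}$ equal to $-1$ around each monomer, and take $\varepsilon=1$ if $g=1$. For $(\chi,\rho)\in\cR$, let $E=\varepsilon\chi\rho$ be the corresponding flat rank two bundle on $\Sigma\setminus(\bp\cup\bz)$. Orient the edges of $\Gamma_\delta$ arbitrarily. For a section $\omega$ of $E$ over the white vertices of $G_\delta$, set
\begin{equation}\label{eq:K}
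(K\omega)(v)=\sum_{e\ni v}\pm c(v,e)\,\omega(e),\qquad (K\omega)(f)=\sum_{e\subset\partial f}\pm\,\omega(e),
\end{equation}
with parallel transport understood. The sign is $+$ if $e$ points away from $v$, respectively counterclockwise around $f$.

We identify the fibres with $\CC^2$ by transport along paths from a base point $x_*$. Changing these paths multiplies $\det K$ by $\chi(2a)$ for some $a\in H_1$. We write $\doteq$ for equality up to a factor $C\chi(2a)$, where $C\neq0$ and $a\in H_1$ may depend on $\delta$ but not on $(\chi,\rho)$.

\begin{proposition}\label{prop:exp}
There are signs $s(\sigma,\lambda)=\pm1$, depending on $\delta$, such that
\begin{equation}
\det K\doteq\sum_{\sigma,\lambda}s(\sigma,\lambda)\,2^{-|\lambda|}\,\PP_\delta(\sigma,\lambda)\,\chi(\sigma)\tr_\lambda\rho .
\end{equation}
\end{proposition}

\begin{proof}
We start with the expansion of \cite{Ken}. Group the terms of $\det K$ by the edges they use, which form doubled edges and disjoint loops. Since $SL_2$ preserves the skew form on $\CC^2$, the sum over the indices in $\CC^2$ gives $1$ for a doubled edge and $\tr\rho(\gamma)$ for a loop $\gamma$, up to a sign independent of $\rho$. For $\rho=1$, $\det K$ is the square of a scalar determinant. Therefore
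\begin{equation}
\det K\doteq\EE\Big[\sgn(m_1)\sgn(m_2)\,\chi(\sigma)\prod_{\text{loops }\gamma}\tfrac12\tr\rho(\gamma)\Big],
\end{equation}
where $\sgn(m)$ is the sign of $m$ in the determinant of the scalar matrix \eqref{eq:K} twisted by $\varepsilon$. The deleted loops have trace $2$. It remains to show that $\sgn(m_1)\sgn(m_2)$ is a function of $(\sigma,\lambda)$.

The signs in \eqref{eq:K} have product $-1$ around each quadrilateral. Around the octagon created by removing $e_i$ their product is $+1$, and $\varepsilon$ changes it to $-1$. They are thus Kasteleyn signs for $G_\delta\subset\Sigma$. By \cite{CR}, we have $\sgn(m)=\sgn(m_0)(-1)^{q([m-m_0])}$ for a function $q:H_1\to\ZZ/2$ satisfying $q(a+b)=q(a)+q(b)+a\cdot b$.

Put $a_i=[m_i-m_0]$ and $b=a_1-a_2$. Then $\sigma\cdot b=-2a_1\cdot a_2$, and so
\begin{equation}\label{eq:sign}
\sgn(m_1)\sgn(m_2)=(-1)^{q(\sigma)+\sigma\cdot b/2}.
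\end{equation}
The class $b$ is the sum of the loops of $\lambda$, with some orientations. Reversing a loop $\gamma$ changes $\sigma\cdot b/2$ by $\pm\sigma\cdot\gamma$. This number is even, since $\sigma\equiv b$ modulo $2$ and $b\cdot\gamma=0$.
\end{proof}

From here to the end of Section \ref{sec:det} we assume $n\ge1$. If $n=0$, we add a marked point around which $\rho$ has trivial monodromy. The group $\pi=\pi_1(\Sigma\setminus(\bp\cup\bz),x_*)$ is then free of rank $d=4g-3+n$, and we fix free generators. We also write $x_*$ for a vertex nearest to the base point.

A cocycle $\theta$ on $\pi$ with values in $E$ is given by its values on the generators, so $\theta\in(\CC^2)^d$. It defines a flat affine bundle $E_\theta$ with monodromy $u\mapsto E(\gamma)u+\theta(\gamma)$. Near a monomer the monodromy is a point reflection. Subtracting its centre from a section $u$ gives a section $u^\circ$ that changes sign around the monomer. Near a marked point $z$ the monodromy is
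\begin{equation}\label{eq:affmon}
u\mapsto(1+N_z)u+\theta_z,\qquad N_z^2=0,
\end{equation}
with $\theta_z$ linear in $\theta$. Let $v_i^1,v_i^2$ be the endpoints of $e_i$, and let $v_z$ be the vertex of $\Gamma_\delta$ on the quadrilateral containing $z$. Finally, let $Q_\theta$ be the transition operator of the walk on sections of $E_\theta$, and $Q$ its linear part.

\begin{proposition}\label{prop:sys}
We have $\det K\doteq\det\mathcal S$, where $\mathcal S$ is the linear map
\begin{equation}\label{eq:S}
\mathcal S(u,\theta)=\Big(u-Q_\theta u;\ \ u(x_*);\ \ \big(u^\circ(v_i^1),u^\circ(v_i^2)\big)_{i};\ \ \big(N_zu(v_z)+\theta_z\big)_{z}\Big),
\end{equation}
and $u$ ranges over the sections of $E_\theta$ on the vertices of $\Gamma_\delta$.
\end{proposition}

\begin{proof}
Add to $\Gamma_\delta$ an edge $e_i'$ parallel to $e_i$, so that the two enclose $p_i$. Add also a small loop $e_z$ at $v_z$ enclosing $z$. Removing the enclosed open discs leaves a cell complex $Y$ with fundamental group $\pi$. Consider the map on $E$-valued $1$-cochains of $Y$ that records the coboundary, the vertex sums in \eqref{eq:K}, and the values on $e_i,e_i',e_z$. It is block triangular, with determinant $\pm\det K$.

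The universal cover of $Y$ is contractible, so its reduced cellular chain complex is an exact sequence of free $\ZZ[\pi]$-modules. The last module has a basis consisting of the differences $x-x_*$, for one lift of each vertex $x\ne x_*$, and of the elements $(\gamma-1)x_*$, for the generators $\gamma$. Taking homomorphisms to $\CC^2$ gives the exact sequence
\begin{equation}
0\to\{(u,\theta):u(x_*)=0\}\xrightarrow{\ \mathrm d\ }C^1(Y;E)\xrightarrow{\ \mathrm d\ }C^2(Y;E)\to0 .
\end{equation}
The Whitehead group of a free group is trivial \cite{Sta}. Hence the determinant of this sequence is $\pm\det E(\gamma)=\pm\chi(2\gamma)$, for some $\gamma\in\pi$ independent of $E$.

Up to this factor, we may drop the coboundary rows and substitute $\omega=\mathrm du$ in the other rows. The vertex sums become $Q_\theta u-u$. The values on $e_i$ and $e_i'$ become $\pm u^\circ(v_i^2)-u^\circ(v_i^1)$, and the value on $e_z$ becomes $N_zu(v_z)+\theta_z$. This gives \eqref{eq:S}.
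\end{proof}

\section{Local analysis at the monomers and the marked points}\label{sec:local}

All estimates below hold for $\delta$ small enough. The walk \emph{leaves} a set at its first step whose edge is not contained in that set.

We use two consequences of (H2) and the Markov property. First, the convergence extends to the walk stopped after finitely many successive hitting times of piecewise smooth sets. Second, for fixed $r$, the number of successive displacements of size $r$ made before hitting a fixed open set has geometric tails, uniformly in $\delta$ and in the starting point. We use the maximum principle in the following form: if $h$ is harmonic in a domain, then any vertex $x$ is joined to the boundary by a path on which $h\ge h(x)$.

\begin{lemma}\label{lem:basic}
(a) Uniformly bounded harmonic functions on a disc are asymptotically equicontinuous on compact subsets, and their limits are harmonic. The same holds on the double cover of a disc branched at a monomer.

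(b) Let $U$ be a disc with piecewise smooth boundary, possibly with slits, and let $r>0$. Let $x_0$ be a vertex within $\delta$ of a fixed point of $U$. Let $h(x)$ be the probability that the walk from $x$ leaves $U$ through a given set of steps, all ending at the same vertex $y$. Then $h(x)\le Ch(x_0)$ whenever $\operatorname{dist}(x,y)\ge r$, with $C$ independent of $\delta$ and of the set of steps.
\end{lemma}

\begin{proof}
(a) If $x'$ is close to $x$, then with probability close to one the walk from $x'$ makes a loop around $x$ before leaving the disc. It then meets the path on which $h\ge h(x)$, so $h(x')\ge h(x)-o(1)\sup|h|$. By (H2), limits have the mean value property. The argument also applies to the lifted walk, and the branch point is a removable singularity of the limit.

(b) There is a path in $U$ from $x$ to a neighbour of $y$ on which $h\ge h(x)$. Choose finitely many smooth curves from the fixed point, each staying in $U$ or ending with a transversal crossing of $\partial U$. Choose them so that they, and all uniformly close curves stopped at $\partial U$, cut $U$ into pieces of diameter less than $r/2$. With probability bounded below, independent walks from $x_0$ follow these curves, and then one of them meets the path. Hence a single walk meets the path before leaving $U$ with probability at least $1/C$, which proves the claim.
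\end{proof}

\subsection{Harmonic functions at a monomer}

Fix a monomer $p$, with removed edge $e=v^1v^2$. Let $\mathbb D$ be the double cover of a small disc, branched at $p$, with a coordinate $\zeta$ in which the deck transformation is $\zeta\mapsto-\zeta$. Fix lifts of $v^1$ and $v^2$, and put $\ev(h)=(h(v^1),h(v^2))$. These two values at neighbouring vertices turn out to determine the gradient of the limit.

\begin{proposition}\label{prop:mon}
There are invertible real $2\times2$ matrices $M_\delta$ with the following property. If $h_\delta$ are uniformly bounded odd harmonic functions on $\mathbb D$ converging locally uniformly to $h$, then
\begin{equation}
M_\delta\ev(h_\delta)\to\nabla h(0).
\end{equation}
In particular, $|M_\delta\ev(h_\delta)|\le C\sup|h_\delta|$ for all odd harmonic $h_\delta$.
\end{proposition}

\begin{proof}
It suffices to treat real functions. The main point is that $\ev(h_\delta)=0$ forces $\nabla h(0)=0$.

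\step{1. Disjoint paths.}
Take a dimer cover of positive weight. No disc is bounded by a cycle of $\Gamma_\delta$ in which every edge is either removed or matched to one of its endpoints. Indeed, the vertices and faces inside such a cycle would be matched to edges inside it, whereas they outnumber these edges by one, by Euler's formula.

Starting from $v^1$ and from $v^2$, follow the matched edges. The two paths have positive weight. By the observation just made, they are self-avoiding and disjoint until they leave the disc. Their lifts are four disjoint paths in $\mathbb D$, starting on the boundary of the face that contains $0$.

\step{2. Paths along the nodal line.}
Suppose that $\ev(h_\delta)=0$ along a sequence, and that $\nabla h(0)\neq0$. Then $h$ is the real part of an odd local coordinate. After multiplying by a constant, we may assume that $h=\Re\zeta$ on $\{|\zeta|<4\}$. If $\eta\to0$ slowly enough, there are connected components $B_\pm$ of $\{\pm h_\delta>0\}$ in this disc that contain all vertices with $|\zeta|\le3$ and $\pm\Re\zeta\ge\eta$.

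We claim that every path $\gamma$ from the central face to $\{|\zeta|\ge2\}$ on which $h_\delta\ge0$ meets $B_+$ or is adjacent to it. Suppose not. Then $\gamma$ stays in the strip $|\Re\zeta|<\eta$ until it reaches $|\zeta|=2$. We may assume that it crosses the square $R=\{|\Re\zeta|<\frac12,\ |\Im\zeta-1|<\frac12\}$ from bottom to top.

Fix a vertex near $i+\frac14$. Let $V$ be the set of vertices joined to it by a path in $R$ avoiding $\gamma$. Let $B$ be the set of those joined to it by a path in $R$ on which $h_\delta>0$. Then $B\subset V\cap B_+$. Define
\begin{equation}
\tilde h=h_\delta\ \text{ on }B,\qquad \tilde h=\min(h_\delta,0)\ \text{ on }V\setminus B,\qquad \tilde h=0\ \text{ elsewhere}.
\end{equation}
This function is superharmonic at each vertex $x$ whose edges lie in $R$:
\begin{itemize}
\item If $x\in B$, no neighbour of $x$ is on $\gamma$. So $\tilde h=h_\delta$ at $x$ and at all its neighbours.
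\item If $x\in V\setminus B$ and $h_\delta(x)\le0$, then $\tilde h(x)=h_\delta(x)$. The neighbours of $x$ lie in $V\cup\gamma$, where $\tilde h\le h_\delta$.
\item In the remaining cases $\tilde h(x)=0$ and $x$ has no neighbour in $B$. So $\tilde h\le0$ at all its neighbours.
\end{itemize}
Since $\gamma$ separates $V$ from $\{\Re\zeta<-2\eta\}$, the function $\tilde h$ converges to $\max(\Re\zeta,0)$ locally uniformly in $R$. By (H2) this limit would be superharmonic, which is false. This proves the claim. The same statement holds for $B_-$ and paths on which $h_\delta\le0$.

\step{3. Vanishing of the gradient.}
We conclude with a planarity argument familiar from Tutte's embedding theorem \cite{Tut}. For each of the four paths of Step 1, let $Z_j$ be its maximal initial segment on which $h_\delta=0$, stopped if it reaches $|\zeta|\ge2$. If $Z_j$ does not get that far, its last vertex has a step of positive weight to a vertex where $h_\delta\ne0$. By harmonicity it has a neighbour where $h_\delta>0$, and by the maximum principle $Z_j$ extends to $\{|\zeta|\ge2\}$ through vertices where $h_\delta>0$.

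In both cases, Step 2 shows that $Z_j$ is adjacent to $B_+$, and likewise to $B_-$. Then $Z_1,Z_2,Z_3$ on one side, and $B_+$, $B_-$ and a point of the central face on the other, form a $K_{3,3}$ minor in the plane. This contradiction shows that $\nabla h(0)=0$.

\step{4. Construction of $M_\delta$.}
Let $h_\delta^1,h_\delta^2$ be the discrete harmonic extensions of the boundary values of $\Re\zeta,\Im\zeta$ on $\mathbb D$, in the original coordinate. By Step 3, no unit linear combination of them is annihilated by $\ev$ when $\delta$ is small. Let $M_\delta$ be the inverse of the matrix with columns $\ev(h^1_\delta),\ev(h^2_\delta)$.

Given $h_\delta\to h$, put $a_\delta=M_\delta\ev(h_\delta)$. The functions $(h_\delta-a_\delta^1h^1_\delta-a_\delta^2h^2_\delta)/(1+|a_\delta|)$ are bounded and annihilated by $\ev$. Step 3, applied along subsequences, shows first that $a_\delta$ is bounded and then that $a_\delta\to\nabla h(0)$. The last assertion follows by compactness from Lemma \ref{lem:basic}(a).
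\end{proof}

\subsection{Winding around a marked point}

Fix a marked point $z$ and a coordinate $\zeta$ centred at it. Write $D_r=\{|\zeta|<r\}$ and $v=v_z$. Let $\tau$ be the time at which the walk leaves $D_1$, and put $\Pi(x,y)=\PP_x(X_\tau=y)$. Slit $D_1$ along a radius, and let $w\in\ZZ$ be the signed number of crossings of the slit up to time $\tau$.

Hypothesis (H2) gives no bound on $\EE_x[w]$, because the graph may contain a microscopic vortex. What can be controlled is the covariance
\begin{equation}
\Phi(x,y):=\EE_x\big[w\,\big(1_{X_\tau=y}-\Pi(v,y)\big)\big].
\end{equation}

\begin{proposition}\label{prop:wind}
For $\frac14\le|x|\le\frac34$ we have $|\Phi(x,y)|\le C\,\Pi(v,y)$. If $x_\delta$ converges to a point of this annulus off the slit, and $f$ is bounded and piecewise continuous on the unit circle, then $\sum_y\Phi(x_\delta,y)f(y)$ converges to a limit that does not depend on the graphs.
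\end{proposition}

\begin{proof}
By the \emph{winding} of a path we mean the change of $\frac1{2\pi}\arg\zeta$ along it.

\step{1. One excursion.}
Let $h$ be harmonic on $D_{4r}$, with $h(v)=0$ and $|h|\le1$. Start the walk at a vertex $x$ with $|x|=r+o(1)$, and stop it at the time $\tau'$ when it leaves $D_{2r}$. We show that its winding $W$ satisfies
\begin{equation}\label{eq:exc}
\big|\EE_x[W\,h(X_{\tau'})]\big|\le C,
\end{equation}
with $C$ absolute, once $\delta$ is small in terms of $r$.

There is a simple arc $\kappa$ from $z$ to $\partial D_{2r}$ that crosses each edge at most once, and crosses only edges $xx'$ with $h(x)h(x')\le0$. Otherwise the face containing $z$ would be surrounded by a cycle on which $h$ has a constant strict sign, contradicting $h(v)=0$. Let $\Theta$ be a branch of $\frac1{2\pi}\arg\zeta$ on $D_{2r}\setminus\kappa$, shifted so that its values on the circle lie in $[0,1]$. If $k_t$ is the signed number of crossings of $\kappa$ up to time $t$, then
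\begin{equation}\label{eq:Wk}
W=k_{\tau'}-\Theta(x)+O(1).
\end{equation}

The process $H_t=h(X_t)$ is a martingale, and $k_{t+1}\ne k_t$ only if $H_tH_{t+1}\le0$. As in Tanaka's formula,
\begin{equation}
\big|\EE[k_{\tau'}H_{\tau'}]\big|=\Big|\EE\sum_{t<\tau'}(k_{t+1}-k_t)H_{t+1}\Big|
\le\EE\sum_{t<\tau'}\big(|H_{t+1}|-\sgn(H_t)H_{t+1}\big)=\EE|H_{\tau'}|-|H_0|\le1 .
\end{equation}

It remains to bound $\Theta(x)h(x)$. Let $\mathcal A$ be the event that $H_t$ keeps the strict sign of $H_0$ up to time $\tau'$. By optional stopping, $|h(x)|\le\PP(\mathcal A)$. On $\mathcal A$ the walk avoids $\kappa$. Each of its excursions inside the circle $|\zeta|=|x|$ then has winding at most $1$ in absolute value, as one sees from a branch of the argument in that disc cut along an initial part of $\kappa$.

Let $\mathcal N$ be the number of successive displacements of size $r/10$ before $\tau'$. At most $\mathcal N$ of these excursions reach $D_{r/2}$, and the rest of the path lies outside $D_{r/2}$. Hence $|W|\le C(1+\mathcal N)$ on $\mathcal A$. By \eqref{eq:Wk} the same bound holds for $|\Theta(x)|$ on $\mathcal A$. Thus $|\Theta(x)h(x)|\le C\,\EE[1+\mathcal N]$, which is bounded by (H2) and scale invariance. This proves \eqref{eq:exc}.

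\step{2. Removing the small scales.}
Take $h=\Pi(\cdot,y)-\Pi(v,y)$. It vanishes at $v$, and its terminal value is $1_{X_\tau=y}-\Pi(v,y)$. By Lemma \ref{lem:basic}, $\sup_{D_{4r}}|h|\le\epsilon(r)\Pi(v,y)$ for small $\delta$, where $\epsilon(r)\to0$ as $r\to0$.

Consider the successive excursions from a visit to $D_r$ until the next exit from $D_{2r}$. As $\delta\to0$, their expected number tends to the Brownian value $\log(1/|x|)/\log2\le2$. Let $w_r$ be $w$ minus the windings of these excursions. The Markov property and \eqref{eq:exc} give
\begin{equation}\label{eq:wr}
\big|\Phi(x,y)-\EE_x\big[w_r\big(1_{X_\tau=y}-\Pi(v,y)\big)\big]\big|\le C\epsilon(r)\,\Pi(v,y).
\end{equation}
For fixed $r$, the variable $w_r$ has geometric tails, and $(w_r,X_\tau)$ converges in law to its Brownian analogue. Summing \eqref{eq:wr} against $f$, and letting $\delta\to0$ and then $r\to0$, proves the convergence.

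\step{3. The pointwise bound.}
Fix a small $r$. By \eqref{eq:wr}, it suffices to bound $\EE_x[|w_r|;X_\tau=y]$. Let $\tau_1<\tau_2<\dots$ be the successive times at which the walk comes within distance $\frac1{10}$ of $y$ after having been at distance at least $\frac15$. If $X_\tau=y$, the walk winds by less than $1$ after the last of these times. Therefore
\begin{equation}
\EE_x[|w_r|;X_\tau=y]\le\sum_j\EE_x\big[(C+|w_r(\tau_j)|)\,\Pi(X_{\tau_j},y);\ \tau_j<\tau\big]\le C'\,\Pi(v,y),
\end{equation}
by Lemma \ref{lem:basic}(b) and the geometric tails.
\end{proof}

\section{The scaling limit of the determinant}\label{sec:det}

We now cut $\Sigma$ into discs and move the system \eqref{eq:S} onto the cuts. The use of Fredholm determinants to count loops that cross between two sets follows \cite{Dub09}. See also \cite{Pang} for the convergence of planar loop measures under an additional crossing estimate.

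Let $D$ be a union of disjoint coordinate discs $\{|\zeta|<1\}$ around the marked points, and let $O$ be the union of the discs $\{|\zeta|\le\frac12\}$. Choose a system $A_0$ of disjoint smooth arcs with endpoints on $\partial O$, and a disjoint parallel copy $A_1$, such that each $U_j=\Sigma\setminus(O\cup A_j)$ is a disc. We take all curves transversal, and we place the monomers and $x_*$ in $(U_0\cap U_1)\setminus\overline D$. The slits of $D$ avoid the endpoints of the arcs.

Divide $\partial D$ into finitely many closed arcs, each disjoint from $A_0$ or from $A_1$. Let $\cX$ be the disjoint union of these arcs and of the arcs of $A_0$ and $A_1$. Give each arc of $\cX$ a label $j\in\{0,1\}$ such that the arc is disjoint from $A_j$. Let $\cX_\delta$ be the set of pairs formed by an arc and a vertex within distance $\delta$ of it. The bundles are trivialised near each arc, and on each slit disc, by transport along fixed paths from $x_*$.

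We give the walk a \emph{state} in $\{0,1,2\}$, which changes as follows.
\begin{itemize}
\item In state $j\in\{0,1\}$ the walk runs until it leaves $U_j$. If the last step meets $O$, the state becomes $2$. Otherwise that step meets an arc of $A_j$, and the state becomes $1-j$.
\item In state $2$ the walk runs until it leaves $D$. The state then becomes the label of the nearest arc of $\partial D$.
\end{itemize}
A change into state $0$ or $1$ is called a \emph{renewal}. It takes place at a point of $\cX_\delta$ whose label is the new state.

Let $u$ be a section of $E_\theta$ over $\cX_\delta$. For $x$ in the disc of $D$ around $z$, put
\begin{equation}\label{eq:sharp}
u^\sharp(x,2):=\sum_y\big(\Pi(x,y)+\Phi(x,y)N_z\big)u(y),\qquad \bar u_z:=\sum_y\Pi(v_z,y)\,u(y).
\end{equation}
For $j\in\{0,1\}$, run the walk from $x$ until it leaves $U_j$. Read off the value of $u$ if this step is a renewal, and that of $u^\sharp(\cdot,2)$ otherwise. Transport this value back to $x$ along the walk, and let $u^\sharp(x,j)$ be its expectation. For $\xi\in\cX_\delta$ with vertex $x$ and label $j$, we write $u^\sharp(\xi)=u^\sharp(x,j)$.

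\begin{proposition}\label{prop:fred}
We have $\det K\doteq\det(1-\bT_\delta)$, where $1-\bT_\delta$ is the matrix of the map
\begin{equation}\label{eq:T}
(u,\theta)\mapsto\Big(\big(u(\xi)-u^\sharp(\xi)\big)_{\xi\in\cX_\delta};\ \ u^\sharp(x_*,0);\ \ \big(M_\delta\ev\,u^\sharp(\cdot,0)^\circ\big)_{p\in\bp};\ \ \big(N_z\bar u_z+\theta_z\big)_{z\in\bz}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $T(t)$ be the kernel on $\cX_\delta$ that runs the walk until its next renewal, weighted by the holonomy of $E$ and by a factor $t$ per step.

\step{1. Closed walks.}
For small $t$, the function $-\log\det(1-tQ)=\sum_kt^k\tr Q^k/k$ is a sum over closed walks. Likewise, $-\log\det(1-T(t))$ is a sum over closed walks together with a periodic assignment of states having at least one renewal.

After a step meeting $O$ the state is always $2$. So a closed walk meeting $O$ has exactly one periodic assignment, and this has a renewal unless the walk is contained in $D$. For a closed walk avoiding $O$, an assignment with a renewal uses only the states $0$ and $1$, and after a step meeting $A_j$ the state is $1-j$. There is therefore exactly one such assignment if the walk meets both $A_0$ and $A_1$, and none otherwise. By inclusion and exclusion,
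\begin{equation}\label{eq:MV}
\det(1-tQ)=\frac{d_{U_0}(t)\,d_{U_1}(t)\,d_D(t)}{d_{U_0\cap U_1}(t)\,d_{D\setminus O}(t)}\ \det(1-T(t)),
\end{equation}
where $d_U(t)$ is $\det(1-tQ)$ with only the steps contained in $U$ retained. A closed walk $\gamma$ in any of these five sets has $\tr E(\gamma)=2\varepsilon(\gamma)$, so the prefactor does not depend on $(\chi,\rho)$. It is finite and non-zero at $t=1$, because the walk leaves each of the sets almost surely.

\step{2. The remaining rows.}
Let $\hat u(x,j)$ be the expected transported value of $u$ at the next renewal, for the walk started at $x$ in state $j$. Let $\mathcal S'$ be the map \eqref{eq:S} with its first block replaced by $u-\hat u$ on $\cX_\delta$. In the other blocks, replace $u$ by $\hat u(\cdot,0)$ at $x_*$ and at the monomers, and by $\hat u(\cdot,2)$ at the marked points.

Now replace $Q$ by $tQ$ in the equation $u=Q_\theta u$, and deform $\hat u$ by iterating the new equation until the next renewal. For small $t$ and given $\theta$, this equation has a unique solution, and the solution satisfies $u(x)=\hat u(x,j)$ for all $x$ and $j$. Hence $\mathcal S$ and $\mathcal S'$ have the same Schur complement on the space of $\theta$, and their determinants differ by the prefactor in \eqref{eq:MV}. This is an identity between rational functions of $t$. They are regular at $t=1$, since the time to the next renewal has geometric tails and the holonomy grows at most linearly in that time. Thus $\det\mathcal S\doteq\det\mathcal S'$.

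\step{3. Row operations.}
Put $R_z=N_z\bar u_z+\theta_z$. The $w$-th power of \eqref{eq:affmon} sends $u$ to
\begin{equation}
u+w(N_zu+\theta_z)+\binom w2N_z\theta_z=u+wN_z(u-\bar u_z)+\Big(w+\binom w2N_z\Big)R_z .
\end{equation}
Taking expectations, we see that $\hat u(x,2)-u^\sharp(x,2)$ is a matrix multiple of $R_z$, and that
\begin{equation}
N_z\hat u(v_z,2)+\theta_z=\big(1+\EE_{v_z}[w]\,N_z\big)R_z .
\end{equation}
The matrix on the right has determinant one. We may therefore replace the last rows of $\mathcal S'$ by the $R_z$, and then use them to replace $\hat u$ by $u^\sharp$ in all the other rows. Finally, we multiply the monomer rows by $M_\delta$, which does not depend on $(\chi,\rho)$, and apply Proposition \ref{prop:sys}.
\end{proof}

\begin{theorem}\label{thm:det}
The functions $\det(1-\bT_\delta)$ are uniformly bounded on compact subsets of $\cR$. They converge pointwise to a function $\cZ$ that does not depend on the graphs. Moreover, $\cZ(\chi,1)\ne0$ for generic unitary $\chi$.
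\end{theorem}

\begin{proof}
We view $\bT_\delta$ as a kernel on $\cX_\delta$ together with $d$ isolated points, which carry the coordinates of $\theta$. We check the three hypotheses of Lemma \ref{lem:fred} in Appendix \ref{app:fred}. All constants are uniform for $(\chi,\rho)$ in a compact set.

\step{1. Domination.}
Let $x$ stay at a fixed distance from $A_j$, and consider the coefficient of $u(\eta)$ in $u^\sharp(x,j)$. Since $U_j$ is a disc without marked points, the holonomy of $E$ up to the exit from $U_j$ is bounded.

If $\eta$ lies on $A_j$, Lemma \ref{lem:basic}(b) bounds the coefficient by $C$ times the probability that the walk from $x_*$ leaves $U_j$ at $\eta$. If $\eta$ lies on $\partial D$, the same lemma and Proposition \ref{prop:wind} bound it by $C\,\Pi(v_z,\eta)$. These bounds define a measure $\nu_\delta$ of bounded mass.

The translation part of the holonomy of $E_\theta$ in $U_j$ comes from composing point reflections. It therefore grows at most linearly in the number of displacements of a fixed small size. By the geometric tails, the coefficients of $\theta$ are bounded as well.

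\step{2. Equicontinuity and convergence.}
Each coefficient is harmonic as a function of $x\in U_j$. Lemma \ref{lem:basic}(a) and Step 1 give its equicontinuity relative to $\nu_\delta(\eta)$, except near the endpoints of the arcs on $\partial O$. From a point near such an endpoint, the walk meets $O$ after a small displacement, with probability close to one. The coefficient there is thus within $o(1)\nu_\delta(\eta)$ of an average of nearby coefficients of $u^\sharp(\cdot,2)$. These are harmonic and $O(\nu_\delta(\eta))$ in a neighbourhood of the endpoint, so equicontinuity holds there too.

If $u$ is the restriction of a continuous section on $\cX$, then $u^\sharp(x,j)$ converges, by (H2) and Proposition \ref{prop:wind}. Here we use that Brownian motion almost surely avoids the monomers and the finitely many exceptional boundary points.

This treats the first two blocks of rows in \eqref{eq:T}. Near a monomer, each coefficient of $u^\sharp(\cdot,0)^\circ$ is an odd harmonic function, so Proposition \ref{prop:mon} gives domination and convergence for the third block. The fourth block is covered directly by (H2). Lemma \ref{lem:fred} now gives the bound and the convergence.

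\step{3. Non-vanishing.}
Let $\rho=1$, let $\chi$ be unitary, and suppose that $\cZ(\chi,1)=0$. By Hurwitz's theorem applied to $s\mapsto\det(1-s\bT_\delta)$, the matrix $\bT_\delta$ has an eigenvalue tending to $1$. The corresponding eigenvectors, normalised in the supremum norm, are asymptotically equicontinuous. A subsequence therefore converges to a non-zero pair $(u,\theta)$ in the kernel of the limit of \eqref{eq:T}.

Here $N_z=0$ and $\theta_z=0$, so the three sections $u^\sharp(\cdot,j)$ are harmonic on $U_0$, $U_1$ and $D$. The first two agree on the boundary of $U_0\cap U_1$, hence inside it by the maximum principle. They agree with the third on the boundary of $D\setminus O$, hence inside it. We obtain a harmonic section $u$ of $E_\theta$ on $\Sigma\setminus\bp$, bounded near $\bp$. It satisfies $u(x_*)=0$, and its gradient on the double cover vanishes at each monomer. If $\mathrm du$ were zero, both $u$ and $\theta$ would vanish.

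Let $L$ be the line bundle of $\varepsilon$-twisted holomorphic differentials that vanish to order at least $\frac12$ at each monomer. Its square is the bundle of quadratic differentials vanishing on $\bp$, so $\deg L=g-1$. A component of $\partial u$, or of the conjugate of $\bar\partial u$, is a non-zero section of $L\otimes\chi$ or of $L\otimes\chi^{-1}$. Effective classes form a proper subvariety of $\mathrm{Pic}^{g-1}(\Sigma)$, so this is impossible for generic $\chi$.
\end{proof}

\section{The limit law of the lamination}\label{sec:law}

To pass from determinants to probabilities we need a Cauchy estimate for the functions $\tr_\lambda$. For punctured planar domains it is due to Basok and Chelkak \cite{BC}. As in their work, we combine D.~Thurston's positivity theorem with a hyperbolic structure. Here these give a submultiplicative norm, which leads to a short proof in any genus. We again allow $n=0$.

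\begin{lemma}\label{lem:cauchy}
For every $R\ge1$ there are a constant $C$ and a compact set $\mathcal K$ of representations $\rho$, unipotent around $\bz$, such that every finite sum over macroscopic laminations satisfies
\begin{equation}\label{eq:cauchy}
\sum_\lambda|c_\lambda|R^{\ell(\lambda)}\le C\sup_{\rho\in\mathcal K}\Big|\sum_\lambda c_\lambda\tr_\lambda\rho\Big| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the ring of regular functions on the $SL_2(\CC)$ character variety of $\Sigma\setminus\bz$. We use three known facts.
\begin{itemize}
\item $\mathcal O$ is finitely generated, and it has the basis $\tr_\mu$, where $\mu$ runs over all multicurves, loops around a marked point included \cite{Bul,PS,CM}.
\item The ideal $\mathcal I$ generated by the functions $\tr\rho(\gamma_z)-2$, where $\gamma_z$ encircles $z$, is prime \cite{FKL}.
\item Let $\rho_0$ be a lift to $SL_2(\mathbb R)$ of the holonomy of our hyperbolic metric, and put $t_\gamma=\sgn(\tr\rho_0(\gamma))\tr\rho(\gamma)$. If $\mu$ consists of $k_i$ copies of distinct curves $\gamma_i$, define the \emph{bracelet} $B_\mu=\prod_iT_{k_i}(t_{\gamma_i})$, where $T_k(x+x^{-1})=x^k+x^{-k}$. The bracelets form a basis of $\mathcal O$ with non-negative structure constants \cite[Theorem 1]{Thu}. The signs in $t_\gamma$ identify $\mathcal O$ with the twisted skein algebra used there.
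\end{itemize}

Define $\|\sum b_\mu B_\mu\|=\sum|b_\mu|\,B_\mu(\rho_0)\,e^{s\ell(\mu)}$, and note that $B_\mu(\rho_0)\ge1$. Resolving crossings does not increase the total length, so $B_\mu B_{\mu'}$ involves only multicurves of length at most $\ell(\mu)+\ell(\mu')$. By positivity, $\|B_\mu B_{\mu'}\|\le\|B_\mu\|\|B_{\mu'}\|$. The norm is therefore submultiplicative.

Let $\Lambda$ send $f\in\mathcal O$ to its coefficients $(c_\lambda)$ modulo $\mathcal I$, measured by the left side of \eqref{eq:cauchy}. The absolute values of the coefficients of $T_k$ sum to at most $2^k$, and $|\mu|\le C\ell(\mu)$. Hence $\|\Lambda f\|\le\|f\|$ if $s$ is large enough.

Choose generators $x_1,\dots,x_k$ of $\mathcal O$. For a polynomial $F=\sum F_\alpha x^\alpha$ we get
\begin{equation}
\|\Lambda F(x_1,\dots,x_k)\|\le\sum_\alpha|F_\alpha|\prod_i\|x_i\|^{\alpha_i}.
\end{equation}
So $F\mapsto\Lambda F(x)$ extends continuously to the entire functions on $\CC^k$. It vanishes on the prime ideal $I=\{F:F(x)\in\mathcal I\}$, and hence on the ideal of entire functions generated by $I$. Let $V\subset\CC^k$ be the zero set of $I$. By Cartan's Theorem B, that ideal consists of all entire functions vanishing on $V$, and every holomorphic function on $V$ extends to $\CC^k$. By the open mapping theorem, $\Lambda$ is continuous for locally uniform convergence on $V$. This is \eqref{eq:cauchy}, with a compact subset of $V$ in place of $\mathcal K$.

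Finally, choose above each point of this compact set a representation that minimises the sum of the squared norms of the generators. These representations form a bounded set. Otherwise, rescaling would give a non-zero tuple of matrices of minimal norm in its orbit, on which all homogeneous invariants of positive degree vanish. This is impossible, because the closure of such an orbit contains $0$.
\end{proof}

\begin{theorem}\label{thm:law}
Assume (H1) and (H2), and fix a norm on $H_1$. The function $\cZ$ has a unique expansion as in \eqref{eq:main} such that $\sum|c_{\sigma,\lambda}|R^{|\sigma|+\ell(\lambda)}<\infty$ for all $R$. Let $\PP(\sigma,\lambda)$ be the probability law proportional to $2^{|\lambda|}|c_{\sigma,\lambda}|$. Then there are deterministic $a_\delta\in H_1$ such that, for every $R\ge1$,
\begin{equation}\label{eq:conv}
\sum_{\sigma,\lambda}\big|\PP_\delta(\sigma+2a_\delta,\lambda)-\PP(\sigma,\lambda)\big|\,R^{|\sigma|+\ell(\lambda)}\longrightarrow0 .
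\end{equation}
In particular, the law of the lamination converges in total variation. The limit does not depend on the graphs, and it is invariant under conformal isomorphisms of $(\Sigma,\bp,\bz)$.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:exp} and \ref{prop:fred}, the function $\det(1-\bT_\delta)$ is a finite sum $\sum c^\delta_{\sigma,\lambda}\chi(\sigma)\tr_\lambda\rho$. Moreover, for some $a_\delta\in H_1$,
\begin{equation}\label{eq:ratio}
\PP_\delta(\sigma+2a_\delta,\lambda)=\frac{2^{|\lambda|}|c^\delta_{\sigma,\lambda}|}{\sum_{\sigma',\lambda'}2^{|\lambda'|}|c^\delta_{\sigma',\lambda'}|}.
\end{equation}

Apply Cauchy's estimate in $\chi$ and then Lemma \ref{lem:cauchy} in $\rho$. By Theorem \ref{thm:det}, the norm $\sum|c^\delta_{\sigma,\lambda}|R^{|\sigma|+\ell(\lambda)}$ is bounded in $\delta$ for every $R$. Only finitely many pairs have $|\sigma|+\ell(\lambda)$ below a given bound. Hence every subsequence of $c^\delta$ has a further subsequence that converges in all these norms.

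On a compact set of representations we have $|\tr_\lambda\rho|\le C^{\ell(\lambda)}$, so any limit is an expansion of $\cZ$. For the same reason \eqref{eq:cauchy} extends to such series, and the expansion is unique. Thus $c^\delta\to c$ in all the norms. Since $\cZ\not\equiv0$, the denominator in \eqref{eq:ratio} has a positive limit, and \eqref{eq:conv} follows.

The function $\cZ$ is built from Brownian paths up to reparametrisation and from auxiliary choices, all of which are carried along by a conformal map. The limit law of $\lambda$ does not depend on these choices, because the discrete law does not.
\end{proof}

\section{Unitary connections and zeta-regularised determinants}\label{sec:zeta}

In this section $g\ge2$, there are no marked points, and $\chi$ and $\rho$ are unitary. Let $\widetilde\Sigma$ be the double cover defined by $\varepsilon$, branched at points $\tilde p_i$. Give it a smooth conformal metric invariant under the involution. Sections of $E$ are odd sections of $\chi\rho$ on $\widetilde\Sigma$, and we denote the Laplacian on them by $\Delta_E$. It has no kernel, since an odd flat section vanishes at $\tilde p_1$. Each $E_\theta$ therefore has a unique harmonic section $u_\theta$ that is bounded near $\bp$.

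The group $\pi_1(\Sigma\setminus\bp)$ is freely generated by $2g$ handle loops and by loops $\gamma_1,\dots,\gamma_{2g-3}$ around monomers. Cocycles with $\theta(\gamma_1)=0$ are given by their values on the other $4g-4$ generators, that is, by the periods of $\mathrm du_\theta$. Let $J_E$ be the square matrix, of size $8g-8$, of the map
\begin{equation}
\theta\mapsto\big(\nabla u_\theta(\tilde p_1),\dots,\nabla u_\theta(\tilde p_{2g-2})\big)
\end{equation}
on these cocycles, in fixed local coordinates on $\widetilde\Sigma$.

\begin{theorem}\label{thm:zeta}
For unitary $\chi$ and $\rho$ we have
\begin{equation}
\cZ(\chi,\rho)\doteq{\det}_\zeta\Delta_E\cdot\det J_E .
\end{equation}
\end{theorem}

\begin{proof}
We use an auxiliary marked point with $N_z=0$, and complete the generators above by a loop around it. The block of $\bT_\delta$ on $\cX_\delta$ is then the renewal kernel $T_\delta$. Let $T$ be its Brownian limit.

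\step{1. The finite determinant.}
The kernel $T_\delta$ is a contraction in the supremum norm. By Lemma \ref{lem:basic}(a), an odd harmonic section bounded by $1$ near $p_1$ is bounded by $\frac12$ on a smaller fixed disc. From any starting point, the walk visits that disc before its second renewal with probability bounded below. Hence $\|T_\delta^2\|\le1-c$ for some $c>0$.

It follows that $\det(1-T_\delta)\to\exp(-\sum_k\tr T^k/k)$. By the gluing argument in the proof of Theorem \ref{thm:det}, the Schur complement converges to the map $\theta\mapsto(u_\theta(x_*),(\nabla u_\theta(\tilde p_i))_i,\theta_z)$ on the cocycles with $\theta_z=0$. Coboundaries give constant sections $u_\theta$, with $\theta(\gamma_1)=2u_\theta(x_*)$. By block triangularity, the determinant of the limiting Schur complement is $\doteq\det J_E$.

\step{2. The Fredholm determinant.}
Let $\mu=\int\mathrm dx\int_0^\infty\frac{\mathrm dt}t\,W^t_{x,x}$ be the Brownian loop measure \cite{LW}, where $W^t_{x,x}$ is the unnormalised bridge measure. Let $T_s$ be the renewal kernel with killing at rate $s$, and write $|\gamma|$ for the duration of a loop. Then
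\begin{equation}\label{eq:loop}
\frac1k\tr T_s^k=\int e^{-s|\gamma|}\tr E(\gamma)\,1_{\{\gamma\text{ has }k\text{ renewals}\}}\,\mu(\mathrm d\gamma).
\end{equation}
To see this, apply $-\partial_s$ to the left side. By cyclicity, this marks a time in the first of the $k$ transitions. Re-root the loop at the marked time. It then consists of a path from a point $x$ to its $k$-th renewal, followed by a path back to $x$ with no renewal. By the strong Markov property, and the uniqueness of the assignment of states, the resulting measure is $\int\mathrm dx\int\mathrm dt\,W^t_{x,x}$ restricted to loops with $k$ renewals. This is $-\partial_s$ of the right side, and both sides vanish as $s\to\infty$.

Loops without renewals are contractible in $\Sigma$, so their weight does not depend on $(\chi,\rho)$. For two unitary pairs, with bundles $E,E'$ and kernels $T,T'$, summing \eqref{eq:loop} over $k$ gives
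\begin{equation}
\sum_k\frac{\tr T_s^k-\tr (T'_s)^k}{k}=\int_0^\infty\frac{\mathrm dt}t\,e^{-st}\big(\operatorname{Tr}e^{-t\Delta_E}-\operatorname{Tr}e^{-t\Delta_{E'}}\big).
\end{equation}
The bound of Step 1 holds for $T_s$ uniformly in $0\le s\le1$. The difference of the heat traces decays exponentially at $t=\infty$, and like $e^{-c/t}$ at $t=0$. We may therefore let $s\to0$. The right side becomes $\log\det_\zeta\Delta_{E'}-\log\det_\zeta\Delta_E$, which proves the theorem.
\end{proof}

\begin{remark}
By the last step in the proof of Theorem \ref{thm:det}, $\det J_E$ vanishes exactly when $L\otimes\chi\rho$ or $L\otimes\chi^{-1}\rho$ has a non-zero holomorphic section. On unitary connections, the zeros of $\cZ$ thus form two non-abelian theta divisors. The function $\cZ$ has here the role that the isomonodromic tau function has in the planar case \cite{Dub19}.
\end{remark}

\begin{remark}
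Theorem \ref{thm:law} holds for every finite set of marked points, so it gives the convergence of all cylindrical events in the sense of \cite{BC}. We do not prove tightness of the loops as curves, and we do not identify the limit with a conformal loop ensemble on $\Sigma$.
\end{remark}

\appendix

\section{Convergence of Fredholm determinants}\label{app:fred}

\begin{lemma}\label{lem:fred}
Let $\cX$ be a compact metric space, and let $\cX_\delta$ be finite sets mapped to $o(1)$-dense subsets of $\cX$. Let $T_\delta$ be matrices indexed by $\cX_\delta$, with $2\times2$ blocks, and let $\nu_\delta$ be measures on $\cX_\delta$ of mass at most $M$. Assume that:
\begin{itemize}
\item[(i)] $|T_\delta(\xi,\eta)|\le\nu_\delta(\eta)$;
\item[(ii)] $|T_\delta(\xi,\eta)-T_\delta(\xi',\eta)|\le o(1)\,\nu_\delta(\eta)$, uniformly as $\delta$ and $\operatorname{dist}(\xi,\xi')$ tend to $0$;
\item[(iii)] $T_\delta f(\xi_\delta)\to Tf(\xi)$ whenever $f$ is continuous and $\xi_\delta\to\xi$, for some operator $T$.
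\end{itemize}
Then $\det(1-sT_\delta)$ is bounded in terms of $|s|M$. It converges locally uniformly in $s\in\CC$ to a function determined by $T$.
\end{lemma}

\begin{proof}
After doubling $\cX$, we may assume that the entries are scalars. By (i) and Hadamard's inequality, the coefficient of $s^k$ is at most $k^{k/2}(2M)^k/k!$. The coefficients are polynomials in the traces $\tr T_\delta^k$, so it suffices to show that these traces converge.

By (iii), $Tf$ is continuous and $T_\delta f-Tf\to0$ uniformly. Hence (i)--(iii) also hold for $T_\delta^k$, with $\nu_\delta$ multiplied by a constant. Let $\phi_a$ be a continuous partition of unity with small supports, and take $\xi_a\in\cX_\delta$ converging to a point in the support of $\phi_a$. By (ii), the difference between $\tr T_\delta^k$ and $\sum_aT_\delta^k\phi_a(\xi_a)$ is arbitrarily small when the supports and $\delta$ are small. By (iii), this sum converges to a quantity determined by $T$.
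\end{proof}

\section{The torus without marked points}

As a check, take $\Sigma=\CC/(\ZZ+\tau\ZZ)$, and identify $H_1$ with the lattice. The normalised scalar Kasteleyn determinant converges \cite{DG} to
\begin{equation}
F(\chi)=\sum_{a=a'+a''\tau}(-1)^{q(a)}e^{-S(a)}\chi(a),\qquad S(a)=\frac{\pi|a|^2}{2\Im\tau},\qquad q(a)=a'+a''+a'a''.
\end{equation}
For $\rho=\operatorname{diag}(\psi,\psi^{-1})$ we therefore have
\begin{equation}
\cZ\doteq F(\chi\psi)F(\chi\psi^{-1})=\sum_{\sigma\equiv b\ (2)}(-1)^{q(\sigma)+\sigma\cdot b/2}\,e^{-S(\sigma)/2-S(b)/2}\,\chi(\sigma)\psi(b).
\end{equation}
Write $T_j(x)=\sum_kt_{jk}x^k$, and let $\lambda$ consist of $k\ge1$ parallel loops in a primitive class $\gamma$. The coefficient $c_{\sigma,\lambda}$ vanishes unless $\sigma\equiv k\gamma$ modulo $2$. In that case,
\begin{equation}
c_{\sigma,\lambda}=(-1)^{q(\sigma)+k\sigma\cdot\gamma/2}\,e^{-S(\sigma)/2}\sum_{j\ge k}t_{jk}\,e^{-j^2S(\gamma)/2}.
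\end{equation}
The sign is the one in \eqref{eq:sign}, and it does depend on the flux. Removing it gives the probabilities that one obtains from two independent height monodromies with weights $e^{-S(a)}$ and independent fair orientations of the loops. This agrees with the discrete Gaussian law of \cite{BdT,DG}.

\begin{thebibliography}{99}
\bibitem{BW} T.~Bai and Y.~Wan, \emph{On the crossing estimates for simple conformal loop ensembles}, Int. Math. Res. Not. (2023).
\bibitem{Bas} M.~Basok, \emph{Dimers on Riemann surfaces and compactified free field}, arXiv:2309.14522.
\bibitem{BC} M.~Basok and D.~Chelkak, \emph{Tau-functions \`a la Dub\'edat and probabilities of cylindrical events for double-dimers and CLE(4)}, J. Eur. Math. Soc. 23 (2021), arXiv:1809.00690.
\bibitem{BLR1} N.~Berestycki, B.~Laslier and G.~Ray, \emph{Dimers on Riemann surfaces I: Temperleyan forests}, arXiv:1908.00832.
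\bibitem{BLR2} N.~Berestycki, B.~Laslier and G.~Ray, \emph{Dimers on Riemann surfaces II: conformal invariance and scaling limit}, arXiv:2207.09875.
\bibitem{BdT} C.~Boutillier and B.~de Tili\`ere, \emph{Loop statistics in the toroidal honeycomb dimer model}, Ann. Probab. 37 (2009).
\bibitem{Bul} D.~Bullock, \emph{Rings of $SL_2(\CC)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. 72 (1997).
\bibitem{CM} L.~Charles and J.~March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $SU(2)$}, Comment. Math. Helv. 87 (2012).
\bibitem{CR} D.~Cimasoni and N.~Reshetikhin, \emph{Dimers on surface graphs and spin structures. I}, Comm. Math. Phys. 275 (2007), arXiv:math-ph/0608070.
\bibitem{Dub09} J.~Dub\'edat, \emph{SLE and the free field: partition functions and couplings}, J. Amer. Math. Soc. 22 (2009).
\bibitem{Dub15} J.~Dub\'edat, \emph{Dimers and families of Cauchy--Riemann operators I}, J. Amer. Math. Soc. 28 (2015), arXiv:1110.2808.
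\bibitem{Dub19} J.~Dub\'edat, \emph{Double dimers, conformal loop ensembles and isomonodromic deformations}, J. Eur. Math. Soc. 21 (2019), arXiv:1403.6076.
\bibitem{DG} J.~Dub\'edat and R.~Gheissari, \emph{Asymptotics of height change on toroidal Temperleyan dimer models}, J. Stat. Phys. 159 (2015), arXiv:1407.6227.
\bibitem{FKL} C.~Frohman, J.~Kania-Bartoszynska and T.~L\^e, \emph{Sliced skein algebras and geometric Kauffman bracket}, arXiv:2310.06189.
\bibitem{Ken} R.~Kenyon, \emph{Conformal invariance of loops in the double-dimer model}, Comm. Math. Phys. 326 (2014), arXiv:1105.4158.
\bibitem{LW} G.~Lawler and W.~Werner, \emph{The Brownian loop soup}, Probab. Theory Related Fields 128 (2004).
\bibitem{Li} Z.~Li, \emph{Double-dimer loops on isoradial double graphs in simply and multiply connected domains}, arXiv:2612.46565.
\bibitem{OAI} OpenAI, \emph{The curve scaling limit of half-plane double dimers}, preprint (2026), github.com/openai/math.
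\bibitem{Pang} Y.~Pang, \emph{Universality for the 2D random walk loop soup}, arXiv:2603.13161.
\bibitem{PS} J.~Przytycki and A.~Sikora, \emph{Skein algebras of surfaces}, Trans. Amer. Math. Soc. 371 (2019), arXiv:1602.07402.
\bibitem{Sta} J.~Stallings, \emph{Whitehead torsion of free products}, Ann. of Math. 82 (1965).
\bibitem{Thu} D.~Thurston, \emph{Positive basis for surface skein algebras}, Proc. Natl. Acad. Sci. USA 111 (2014), arXiv:1310.1959.
\bibitem{Tut} W.~T.~Tutte, \emph{How to draw a graph}, Proc. London Math. Soc. 13 (1963).
\end{thebibliography}

\end{document}
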